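\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cc}{\mathfrak c}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Convex Bodies with the Least Possible Lattice Point Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B\subset\R^d$ be a convex body with smooth boundary of positive curvature. The error in counting the integer points of $RB$ is classically $\Omega_\pm(R^{(d-1)/2})$. Nowak gained a power of $\log R$ in both directions when $d\geq4$, but only in the negative direction when $d=2,3$. We show that the missing estimates are false: for a dense set of bodies in dimensions $2$ and $3$, the error is bounded above by a constant times $R^{(d-1)/2}$. For almost every translate $RB+\alpha$, we show that the two-sided bound $\mathcal O(R^{(d-1)/2})$ is attained by some body if and only if $d$ is odd.
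\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$, and let $\mathcal K_d$ denote the set of convex bodies $B\subset\R^d$ which contain the origin in their interior, and whose boundary is $C^\infty$ with everywhere positive Gaussian curvature. We give $\mathcal K_d$ the $C^\infty$ topology of support functions, and write $\nu=(d-1)/2$. For $\alpha\in\R^d$ we study the discrepancy
\[P_B(R;\alpha)=\#\big(\Z^d\cap(RB+\alpha)\big)-\operatorname{vol}(B)R^d\]
as $R\to\infty$. We abbreviate $P_B(R)=P_B(R;0)$.

For the disc, Hardy \cite{hardy} showed that the discrepancy is $\Omega_\pm(R^{1/2})$ and $\Omega_-(R^{1/2}(\log R)^{1/4})$. Ingham \cite{ingham} proved that $R^{-1/2}P_B(R)$ is also unbounded above, and this was quantified by Corr\'adi and K\'atai \cite{ck}. Following work of Soundararajan \cite{sound}, Lamzouri \cite{lamzouri} has recently reached the conjectured maximal order on the negative side. The same order is expected on the positive side. For the ball in $\R^3$, the discrepancy is $\Omega_\pm(R(\log R)^{1/2})$ by work of Szeg\H o and Tsang (see \cite{tsang}).

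For a general $B\in\mathcal K_d$, results of Jarn\'ik, Hlawka \cite{hlawka} and Krupi\v cka \cite{krupicka} give
\begin{equation}\label{classical}
P_B(R)=\Omega_\pm(R^\nu).
\end{equation}
Between 1985 and 1991, Nowak \cite{nowak1,nowak2} extended Hardy's theorem by proving
\begin{equation}\label{nowak}
P_B(R)=\Omega_-\big(R^\nu(\log R)^{\nu/d}\big)\quad(d\geq2),\qquad P_B(R)=\Omega_+\big(R^\nu(\log R)^{\nu/d}\big)\quad(d\geq4).
\end{equation}
In dimensions $2$ and $3$, the positive half of \eqref{classical} has not been improved for general bodies since 1957; see the survey \cite[\S3]{ikkn}. Moreover, the method behind \eqref{nowak} needs Fourier coefficients of one sign, and these are not available for general $\alpha$.

The upper bounds in the literature are far larger. One has $P_B(R)\ll R^{131/208+\epsilon}$ in the plane \cite{huxley}, and the exponent $209/335$ has just been obtained for the disc \cite{cgzz}. For $d\geq3$ the general exponents exceed $d-2$ \cite{guo}. The size $R^\nu$ is known to be typical in averaged senses, for example in mean square when $d=2$ \cite{bleher}.

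This leaves two questions. Is $R^{-\nu}P_B(R)$ always unbounded above when $d=2,3$, as it is for the disc and the ball? And can $R^{-\nu}P_B(R;\alpha)$ ever be bounded? In this paper we answer both.

\subsection{Statement of Results}

\begin{remark}
Implied constants may depend on $d$, $\alpha$ and the body. We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to the nearest integer point.
\end{remark}

We begin with lower bounds valid for every body and every $\alpha$. The first extends \eqref{classical}, and is included for completeness.

\begin{theorem}\label{thmlower}
Let $B\in\mathcal K_d$ and $\alpha\in\R^d$. Then $P_B(R;\alpha)=\Omega_\pm(R^\nu)$. If $d$ is even, then
\[(-1)^{d/2}P_B(R;\alpha)=\Omega_+(R^\nu\log\log R).\]
\end{theorem}

Our main results are the following two upper bounds.

\begin{theorem}\label{thmone}
Let $d=2$ or $3$. There is a dense set of bodies $B\in\mathcal K_d$ for each of which there is a constant $C$ with
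\[P_B(R)\leq CR^{\nu}\qquad\text{for all }R\geq1.\]
\end{theorem}

\begin{theorem}\label{thmtwo}
Let $d\geq3$ be odd, and suppose $\|r\alpha\|\gg r^{-1/2}$ for all integers $r\geq1$. There is a dense set of bodies $B\in\mathcal K_d$ such that
\[P_B(R;\alpha)\ll R^{\nu}\qquad\text{for all }R\geq1.\]
\end{theorem}

\begin{remark}
The hypothesis on $\alpha$ holds almost everywhere, and for $\alpha=(2^{1/4},2^{1/2},2^{3/4},0,\dots,0)$. By Theorem \ref{thmlower}, both upper bounds are optimal, and Theorem \ref{thmtwo} fails in every even dimension. By \eqref{nowak}, Theorem \ref{thmone} fails for every $d\geq4$. Thus Ingham's theorem does not extend to general smooth ovals. Our bodies come from a random construction, and we prove no new upper bound for the disc or the ball.
\end{remark}

The role of the dimension can be explained as follows. If $H$ is the support function of $B$, then roughly
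\begin{equation}\label{rough}
R^{-\nu}P_B(R;\alpha)\approx\frac1\pi\Re\Big(e\Big(-\frac{d+1}8\Big)\sum_{m\neq0}a(m)e(RH(m)+m\cdot\alpha)\Big),
\end{equation}
where $a(m)\asymp|m|^{-\nu-1}$. Generically one expects the low frequencies to behave independently, which produces large values of both signs. We prevent this by making every $H(m)$ rational, with very few distinct denominators. The terms can then align only near an approximate period of the series. Near such a period we see a smoothed copy of the series at a small argument $s$, which may be negative.

That copy is singular in two ways. If $\alpha=0$ there is a peak at $s=0$, which points only downwards when $d\leq3$. If $d$ is even there are also logarithmic singularities at negative $s$, which point downwards when $d=2$. When $d$ is odd and $\alpha$ is generic, neither occurs.

Designing a convex curve with prescribed arithmetic goes back to Jarn\'ik \cite{jarnik}, and random boundaries were used by Sinai \cite{sinai} and Major \cite{major} to study local statistics. Our treatment of the high frequencies uses the broad--narrow argument of Bourgain and Guth \cite{bg}, together with classical ideas from the moment problem (Prony's method and the Christoffel function).

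\section{Preliminaries}

Let $B\in\mathcal K_d$ have support function $H$ and gauge function $\rho$. Let $\kappa(\xi)$ be the Gaussian curvature at the boundary point with outward normal in the direction $\xi$. Put
\[a(\xi)=\kappa(\xi)^{-1/2}|\xi|^{-\nu-1},\qquad \cc=e(-(d+1)/8),\qquad N=2d.\]

\subsection{Cut-offs}

Fix even smooth functions $\psi,\varphi$ supported in $[-1,1]$ and non-increasing on $[0,\infty)$, such that $\psi=1$ on $[-\frac12,\frac12]$, $\varphi(0)=1$ and $\hat\varphi\geq0$. (For $\varphi$, normalise the convolution square of an even unimodal bump.) Write $\psi_U(\xi)=\psi(|\xi|/U)$ and $\varphi_U(\xi)=\varphi(|\xi|/U)$. Note that $1-\varphi_U(\xi)\ll|\xi|^2/U^2$.

A \emph{block of size $M\geq1$} is a function $f(\xi)=\chi(\xi/M)$, with $\chi$ smooth and supported in $\frac12\leq|\xi|\leq2$. Its norm is $\|f\|_*=\|\chi\|_{C^{20d}}$. We split smooth functions into blocks using the partition of unity formed by $\psi_1$ and the functions $\psi_{2M}-\psi_M$, for $M=1,2,4,\dots$

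\subsection{The Fourier Expansion}

By stationary phase (see \cite{hlawka} and \cite[\S7.7]{hormander}), for $|\xi|\geq1$ we have
\[\int_Be(x\cdot\xi)\,dx=\frac1{2\pi}\sum_{i=0}^d\Big(\cc\,a_i(\xi)e(H(\xi))+\overline{\cc\,a_i(-\xi)e(H(-\xi))}\Big)+\mathcal O(|\xi|^{-\nu-d-2}).\]
Here $a_0=a$, and $a_i$ is homogeneous of degree $-\nu-1-i$. On the unit sphere, $a_i(\xi)$ is a universal smooth function of $\xi$ and of $\mathcal O_d(1)$ derivatives of $H$ at $\xi$. Define
\[G_i(f;t,\beta)=\sum_{m\in\Z^d\setminus\{0\}}f(m)a_i(m)e(tH(m)+m\cdot\beta),\qquad G=G_0.\]
The \emph{trivial bound} is $G_i(f;t,\beta)\ll Z^\nu\sup|f|$ for $f$ supported in $|\xi|\leq Z$.

Fix a smooth, radial, compactly supported probability density $\vartheta$. Put $W_\Delta(\xi)=\hat\vartheta(\xi/\Delta)$ and
\[\Pi_\Delta(t;\beta)=\frac1\pi\Re\Big(\cc\sum_{i=0}^dt^{-i}G_i(W_\Delta;t,\beta)\Big).\]

\begin{lemma}\label{sandwich}
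For large $R$ and $1\leq\Delta\leq R^d$, there are $R_\pm=R\pm C/\Delta$, with $C=C(B)$, such that uniformly in $\beta$,
\[R_-^\nu\Pi_\Delta(R_-;\beta)-\mathcal O(R^{d-1}/\Delta)\leq P_B(R;\beta)\leq R_+^\nu\Pi_\Delta(R_+;\beta)+\mathcal O(R^{d-1}/\Delta).\]
\end{lemma}

\begin{proof}
The indicator function of $RB$ lies between the convolutions of those of $R_\pm B$ with $\Delta^d\vartheta(\Delta\,\cdot)$. Apply Poisson summation and the expansion above.
\end{proof}

\subsection{Oscillatory Integrals}

Put
\[I(f;t,x)=\int_{\R^d}f(\xi)a(\xi)e(tH(\xi)-x\cdot\xi)\,d\xi.\]
If $f$ is a finite sum of blocks, Poisson summation gives
\begin{equation}\label{poisson}
G(f;t,\beta)=\sum_{x\in\Z^d-\beta}I(f;t,x).
\end{equation}

\begin{lemma}\label{wave}
Let $t\in\R$ and $x\in\R^d$, and write $y_\pm=t\mp\rho(\pm x)$. Let $f$ be a block of size $M$.
\begin{enumerate}[label=(\roman*)]
\item If $M|x|\leq1$, then $I(f;t,x)\ll\|f\|_*M^\nu(1+M|t|)^{-N}$.
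\item If $M|x|\geq1$, then $I(f;t,x)\ll\|f\|_*|x|^{-\nu}\sum_\pm(1+M|y_\pm|)^{-N}$.
\item If $U\geq V\geq\max(1,1/|x|)$, then
\[\cc\,I(\psi_U-\psi_V;t,x)=|x|^{-\nu}\sum_\pm\Big(c_\pm A(\pm x)\Lambda(y_\pm)+\mathcal O\big((1+V|y_\pm|)^{-N}\big)\Big).\]
Here $c_+=-i$, $c_-=e(-d/4)$, $A\asymp1$ is a positive function, and
\[\Lambda(y)=\log^+\min\big(U/V,\,1/(V|y|)\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi=u\theta$, with $\theta$ on the positively curved hypersurface $H(\theta)=1$. Part (i) follows on integrating by parts in $u$.

For $x\neq0$, the function $x\cdot\theta$ has two critical points, both non-degenerate. They are $\theta_\pm=\nabla\rho(\pm x)$, with critical values $\pm\rho(\pm x)$. Suppose $M|x|\geq1$. Apply stationary phase in $\theta$, and integrate the remainder by parts in $u$. This shows that $|x|^\nu I(f;t,x)$ equals
\[\sum_\pm\Big(A(\pm x)e(\pm\nu/4)\int_0^\infty f(u\theta_\pm)e(uy_\pm)\frac{du}u+\mathcal O\Big(\frac{\|f\|_*}{M|x|}(1+M|y_\pm|)^{-N}\Big)\Big),\]
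which gives (ii).

For (iii), write $\psi_U-\psi_V=\int_V^U\chi_0(|\xi|/Z)\,dZ/Z$, where $\chi_0(u)=-u\psi'(u)$. The main terms become $\int_V^Uk(Zy_\pm/|\theta_\pm|)\,dZ/Z$, where $k(y)=-\int_0^\infty\psi'(u)e(uy)\,du$. Since $k$ is a Schwartz function with $k(0)=1$, this integral is $\Lambda(y_\pm)+\mathcal O((1+V|y_\pm|)^{-N})$. Finally, $\cc\,e(\pm\nu/4)=c_\pm$.
\end{proof}

The next lemma contains the restriction $d\leq3$ of Theorem \ref{thmone}.

\begin{lemma}\label{peak}
Let $d=2$ or $3$. For all $U>0$ and $t\in\R$, we have $\Re(\cc\,I(\varphi_U;t,0))\leq0$. Also $I(\varphi_U;t,0)$ and $I(\psi_U;t,0)$ are $\ll\min(U^\nu,|t|^{-\nu})$.
\end{lemma}

\begin{proof}
In polar coordinates, $I(\varphi_U;t,0)$ is an integral with positive weight of the quantities
\[\int_0^\infty u^{\nu-1}\varphi(u/U)e(uy)\,du,\qquad |y|\asymp|t|.\]
The size bounds follow, since $u^{\nu-1}$, $\varphi$ and $\psi$ are non-increasing. If $d=3$, then $\cc=-1$, and the real part of the displayed integral is $\frac12U\hat\varphi(Uy)\geq0$. If $d=2$, the integral is the convolution of $U\hat\varphi(U\cdot)\geq0$ with $(2|y|)^{-1/2}e(\operatorname{sgn}(y)/8)$. Now use $\Re(\cc\,e(1/8))=0$ and $\Re(\cc\,e(-1/8))=-1$.
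\end{proof}

\section{Lower Bounds: Proof of Theorem \ref{thmlower}}

Put $g_U(s)=\cc\,G(\varphi(H/U);s,\alpha)$. As in Hardy's argument, Dirichlet's theorem transfers the values of $g_U$ to large dilations.

\begin{lemma}\label{transfer}
For $s\in\R$ and large $U$, there are $R_1,R_2$ between $U$ and $3(1+|s|)\exp(U^{d+1})$ such that
\[R_2^{-\nu}P_B(R_2;\alpha)-\mathcal O(1/U)\leq\tfrac1\pi\Re g_U(s)\leq R_1^{-\nu}P_B(R_1;\alpha)+\mathcal O(1/U).\]
\end{lemma}

\begin{proof}
There are $\mathcal O(U^d)$ vectors $m$ with $H(m)\leq U$. So some positive multiple $R_0$ of $\lceil2|s|+U^{10d}\rceil$ satisfies $\|R_0H(m)\|\leq U^{-d}$ for all of them, and has $R=R_0+s\leq(1+|s|)\exp(U^{d+1})$.

Take $\Delta=R^{\nu+1}$, and integrate $\Pi_\Delta(t;\alpha)$ against $U\hat\varphi(U(t-R))\geq0$ over $|t-R|\leq R/2$. The tails of this kernel are smaller than any power of $1/R$. Hence the term $i=0$ gives $\frac1\pi\Re g_U(s)+\mathcal O(1/U)$. For $i\geq1$, expand $t^{-i}$ about $R$ to a high order. Each resulting sum is restricted to $H(m)\leq U$, so these terms give $\mathcal O(U^\nu/R)$. Thus $\Pi_\Delta$ takes values on either side of $\frac1\pi\Re g_U(s)$, up to $\mathcal O(1/U)$. Now apply Lemma \ref{sandwich}.
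\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlower}]
Fix a non-zero $x_1\in\Z^d-\alpha$, and take $s=-\rho(-x_1)$. By \eqref{poisson} and Lemma \ref{wave}, $G(f;s,\alpha)\ll\|f\|_*$ for every block $f$. The blocks of $\varphi(H/U)-\psi_U$ have total norm $\mathcal O(1)$. We apply Lemma \ref{wave}(iii) with $V$ a large constant. Here $y_+$ never vanishes, and $y_-=0$ for a finite non-empty set of $x$. Therefore
\begin{equation}\label{logsing}
g_U(s)=e(-d/4)\,C\log U+\mathcal O(1)
\end{equation}
for some $C>0$. In Lemma \ref{transfer} we have $\log U\gg\log\log R_i$, so the second assertion follows.

By \eqref{logsing}, in every dimension there is some $\lambda>0$ with $b=\sum_{H(m)=\lambda}a(m)e(m\cdot\alpha)\neq0$. For large $U$, the trigonometric polynomial $\Re g_U$ has mean zero and a coefficient of modulus at least $|b|/4$. Its positive and negative parts therefore both have mean at least $|b|/8$. Lemma \ref{transfer} now gives the first assertion.
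\end{proof}

\section{The Construction}\label{secconstruct}

Let $H_0$ be the support function of any body in $\mathcal K_d$, and let $N_0$ be large in terms of $d$. We construct a random smooth function $H$, as close to $H_0$ in $C^{N_0}(S^{d-1})$ as we please. It is then the support function of a body $B\in\mathcal K_d$. The same is true of every intermediate function below, and $H,a_0,\dots,a_d$ and their first $d+1$ derivatives are uniformly bounded on the sphere.

\subsection{Parameters}

Choose $L_0$ large in terms of $d$ and $N_0$, then $\varepsilon_0>0$ small, and then $U_1$ large. Define $U_j$ by $\log U_{j+1}=(\log U_j)^3$, and put
\[V_j=U_j^{1/(10d)},\qquad T_j=\exp((\log U_j)^2),\qquad Q_j=p_1\cdots p_j,\]
where $p_j$ is a prime in $[T_j^{100d^2},2T_j^{100d^2}]$. Set $U_0=\frac12$ and $V_0=T_0=0$.

Let $L:[1,\infty)\to[L_0,\infty)$ be non-decreasing and unbounded, with $L(h)\leq L_0+\log\log(3h)$ and with $\log h/L(h)^2$ non-decreasing. We require $L$ to grow sufficiently slowly, in a sense specified after Lemma \ref{prob}. The functions
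\[X(h)=h^{1/(10L(h))},\qquad Y(h)=h^{1/L(h)^2}\]
are non-decreasing, and eventually exceed any power of $\log h$. Also
\begin{equation}\label{params}
X(T_j)\geq U_j^{10d},\qquad U_j^{L(U_j)}\leq T_j^{1/10},\qquad X(h)^{L(X(h))}\leq h^{1/10}.
\end{equation}

To each primitive $m\in\Z^d$ assign, independently, a random \emph{level} $\ell(m)\geq1$ with
\[\mathbb P(\ell(m)\leq j)=F_j(m),\qquad\text{where }F_j(m)=\begin{cases}1&\text{if }|m|\leq V_j,\\ \varphi_{U_j}(m)&\text{otherwise.}\end{cases}\]
Put $F_0=0$. Since $V_{j+1}>U_j$, this is a distribution function in $j$. The event $\ell(m)=j$ forces $V_{j-1}<|m|<U_j$.

\subsection{The Perturbations}

Start from $H_0$. Perform step (A$_m$) for each primitive $m$, in order of increasing length. Perform step (B$_j$) immediately after all $m$ with $|m|\leq U_j$ have been treated. All the variables $\zeta$ and $\ell$ are independent.

\smallskip
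(A$_m$) Let $H^m$ be the current function. Take a smooth function $b_m$, homogeneous of degree $1$ and supported within angle $1/(2|m|^2)$ of $m$, with $b_m(m)=1$ and $\|b_m\|_{C^n(S^{d-1})}\ll_n|m|^{2n}$. Let $\zeta_m$ be uniform on $[0,w_m]$, where $w_m=\varepsilon_0|m|^{-L(|m|)}$. Add $(\zeta_m+\varrho_m)b_m$, where the \emph{rounding term} $\varrho_m\in(-1/Q_{\ell(m)},0]$ makes the new value at $m$ a multiple of $1/Q_{\ell(m)}$.

\smallskip
(B$_j$) Parametrise directions by the faces of the cube $[-1,1]^d$. On the face $\xi_d=1$ write $\xi=q(\theta,1)$; the other faces are treated alike. Divide each face into equal cubes $\PP$, called \emph{patches}, of side $\asymp U_j^{-2}$. Take the side so small that $3\PP$ contains the direction of at most one primitive $m$ with $|m|\leq U_j$. Let $\theta_\PP$ be that direction if it exists, and the centre of $\PP$ otherwise. Add
\[\sum_\PP\sum_{1\leq|\mathbf n|\leq j}\zeta_{\PP,\mathbf n}\,\chi_\PP(\theta)\,q\,(\theta-\theta_\PP)^{\mathbf n}.\]
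Here $\chi_\PP$ is a rescaled bump, equal to $1$ on $2\PP$ and supported in $3\PP$. The variables $\zeta_{\PP,\mathbf n}/\varepsilon_j$ have a fixed smooth density supported in $[-1,1]$, where $\varepsilon_j=\exp(-(\log U_j)^{3/2})$.

\smallskip
The sum of these perturbations converges in every $C^n$, because $L\to\infty$ and because $\varepsilon_j$ and $1/Q_j$ decay faster than any power of $U_j$. It is as small as we please in $C^{N_0}$. This defines $H$.

Distinct primitive vectors $m,m'$ make an angle of at least $1/(|m||m'|)$. Hence no step after (A$_m$) changes the value at $m$, and
\begin{equation}\label{frozen}
H(m)=\big\lfloor Q_{\ell(m)}(H^m(m)+\zeta_m)\big\rfloor\big/Q_{\ell(m)}.
\end{equation}
Let $\tilde a_m$ be the value of $a(m)$ computed from $H^m$. Since $\|H-H^m\|_{C^2}\ll|m|^{-2d}$, we have
\begin{equation}\label{predict}
a(m)-\tilde a_m\ll|m|^{-2d}.
\end{equation}

\section{Upper Bounds: Proof of Theorems \ref{thmone} and \ref{thmtwo}}

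We show that the body of Section \ref{secconstruct} almost surely has the required property. By \emph{Case I} we mean that $d\in\{2,3\}$ and $\alpha=0$. By \emph{Case II} we mean the setting of Theorem \ref{thmtwo}. We write $z\preceq A$ to mean $\Re z\leq CA$ in Case I, and $|\Re z|\leq CA$ in Case II. Constants in almost sure statements may be random.

For compactly supported $f$, real $s$ and an integer $q\geq1$, define
\[\Phi(f;s,q)=\cc\sideset{}{^*}\sum_mf(m)a(m)\sum_{\substack{n\geq1\\ q\mid n}}n^{-\nu-1}e\big(nsH(m)+nm\cdot\alpha\big),\]
where the star restricts to primitive vectors. The two main steps are as follows.

\begin{lemma}[High Frequencies]\label{high}
There is $\eta=\eta(d)>0$ such that almost surely the following hold.
\begin{enumerate}[label=(\roman*)]
\item For large $t$ and $\Delta\asymp t^{\nu+\eta}$, we have $\Pi_\Delta(t;\alpha)=\frac1\pi\Re\Phi(\varphi_{X(t+3)};t,1)+\mathcal O(1)$.
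\item For $q\geq1$, $s\in\R$, $h=q+|s|+2$ and $U\geq X(h)$, we have
\[\Phi(\varphi_U-\varphi_{X(h)};s,q)\preceq(\log h)^{-2}.\]
\end{enumerate}
\end{lemma}

\begin{lemma}[Low Frequencies]\label{low}
Almost surely, $\Phi(\varphi_{X(t+3)};t,1)\preceq1$ for all $t\geq1$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thmone} and \ref{thmtwo}, assuming Lemmas \ref{high} and \ref{low}]
Take $\Delta=R^{\nu+\eta}$ in Lemma \ref{sandwich}. Lemmas \ref{high}(i) and \ref{low} show that $\Pi_\Delta(R_\pm;\alpha)\preceq1$, and so $P_B(R;\alpha)\preceq R^\nu$. Since $H$ is arbitrarily close to an arbitrary $H_0$, such bodies are dense.
\end{proof}

\subsection{Sketch of Argument}

For the low frequencies, rationality makes each dyadic part of the sum periodic, with a short period. A martingale inequality then replaces it by its conditional mean for all $t$ at once. At level $j$ this mean is negligible, unless $t=bQ_j/q+s$ with $q$ and $s$ small. In that event a run of consecutive levels reassembles into the sum of Lemma \ref{high}(ii).

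For the high frequencies, we split a block into angular sectors. If the block is large, then several separated sectors are large simultaneously. Averaging over the variables of step (B$_j$) bounds the probability of this by the number of solutions of a moment problem, and there are few. Very high frequencies are handled by \eqref{poisson}.

\subsection{The Low Frequencies: Proof of Lemma \ref{low}}

We assume Lemma \ref{high} in this subsection. Put $x_m=H^m(m)$ and
\[E_m(s)=\frac1{w_m}\int_0^{w_m}e(s(x_m+\zeta))\,d\zeta,\qquad E_{m,j}(s)=\frac1{w_m}\int_0^{w_m}e\Big(\frac{s\lfloor Q_j(x_m+\zeta)\rfloor}{Q_j}\Big)d\zeta.\]
By \eqref{frozen}, the expectation of $e(sH(m))$ given all steps before (A$_m$) is
\[\bar E_m(s)=\sum_j(F_j-F_{j-1})(m)\,E_{m,j}(s).\]
The function $E_{m,j}$ has period $Q_j$. Summing a geometric series, we find
\begin{equation}\label{means}
E_m(s)\ll\frac1{w_m|s|},\qquad E_{m,j}(s)\ll\frac1{w_m\dist(s,Q_j\Z)},\qquad E_{m,j}(s)-E_m(s)\ll\frac{|s|}{Q_j}.
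\end{equation}
Define $\Psi$, $\Psi_j$ and $\bar\Psi$ by the formula for $\Phi$, with $a(m)e(nsH(m))$ replaced by $\tilde a_mE_m(ns)$, $\tilde a_mE_{m,j}(ns)$ and $\tilde a_m\bar E_m(ns)$ respectively. If $|f|\leq1$ is supported in $|m|\leq Z$, then all four sums are $\ll q^{-3/2}Z^\nu$, and their terms with $n>T$ contribute $\ll Z^\nu T^{-1/2}$.

\begin{lemma}\label{martingale}
Almost surely the following holds. Let $Z\geq\frac12$, and let $f$ be a compactly supported function of $|m|$, of total variation $\mathcal O(1)$, which vanishes for $|m|\leq Z$. Then uniformly in $s$ and $q$,
\[\Phi(f;s,q)-\bar\Psi(f;s,q)\ll Z^{-1/3}.\]
\end{lemma}

\begin{proof}
By \eqref{predict} and partial summation, it suffices to show that
\[\sideset{}{^*}\sum_{Z<|m|\leq Z'}\tilde a_m\big(e(sH(m))-\bar E_m(s)\big)e(m\cdot\beta)\ll Z^{-1/3}\]
for all dyadic $Z$, all $Z'\leq2Z$, $s\in\R$ and $\beta\in\R^d$. The terms are martingale differences, bounded by constants whose squares have sum $\ll Z^{-1}$. Azuma's inequality \cite{azuma} says that a real martingale with increments bounded by $c_l$ exceeds $u$ with probability at most $\exp(-u^2/(2\sum c_l^2))$. So for fixed $Z',s,\beta$, the sum exceeds $Z^{-1/3}$ in modulus with probability $\ll\exp(-cZ^{1/3})$.

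The sum has period $Q_j$ in $s$, where $j$ is the largest possible level of a vector of length at most $2Z$. Since $V_{j-1}<2Z$, we have $\log Q_j\ll(\log Z)^6$ for large $Z$. The derivatives in $s$ and $\beta$ are $\ll Z^{\nu+1}$. It is thus enough to test $\exp(\mathcal O((\log Z)^6))$ triples $(Z',s,\beta)$, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{low}]
Put $h_0=t+3$ and $X_0=X(h_0)$. By Lemma \ref{martingale},
\[\Phi(\varphi_{X_0};t,1)=\sum_j\Psi_j\big((F_j-F_{j-1})\varphi_{X_0};t,1\big)+\mathcal O(1).\]
If $T_j\geq h_0$ and $n\leq h_0^{1/2}$, then $\dist(nt,Q_j\Z)\geq t$. By \eqref{params} and \eqref{means}, these levels together contribute $\ll X_0^\nu(h_0^{-9/10}+h_0^{-1/4})\ll1$.

The remaining levels, if any, are $1,\dots,J$, where $X_0\geq U_J^{10d}$. In these we may replace $\varphi_{X_0}$ by $1$, at a cost of $\mathcal O(U_J^{\nu+2}X_0^{-2})=\mathcal O(1)$. It remains to show that
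\[\sum_{j\leq J}D_j\preceq1,\qquad\text{where }D_j=\Psi_j(F_j-F_{j-1};t,1).\]

Call the level $j$ \emph{resonant}, with pair $(q,s)$, if
\[t=bQ_j/q+s,\qquad(b,q)=1,\qquad h=q+|s|+2\leq T_j\]
for some integer $b$. If $j$ is not resonant, then $\dist(nt,Q_j\Z)\geq T_j/4$ for all $n\leq T_j/4$. So \eqref{params} and \eqref{means} give $D_j\ll T_j^{-1/3}$.

Suppose that $j$ is resonant, and let $n\leq T_j$. If $q\nmid n$, then $\dist(nt,Q_j\Z)\geq T_j$. If $q\mid n$, then $E_{m,j}(nt)=E_m(ns)+\mathcal O(T_j^2/Q_j)$. Therefore
\[D_j=\Psi(F_j-F_{j-1};s,q)+\mathcal O(T_j^{-1/3}).\]
Define $i\leq j$ by $T_{i-1}<h\leq T_i$. The primes $p_{i+1},\dots,p_j$ exceed $q$, so every level in $[i,j]$ is resonant with the same pair $(q,s)$.

Starting from the largest resonant level and working downwards, we partition the resonant levels into such runs $[i,j]$. Distinct runs have distinct values of $i$, and $h>T_{i-1}$. It therefore suffices to prove, for each run, that
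\begin{equation}\label{run}
\Psi(F_j-F_{i-1};s,q)\preceq(\log h)^{-2}+U_{i-1}^{-1/3}.
\end{equation}

Let $X=X(h)$, $X'=\min(X,U_j)$ and $f=\varphi_{U_j}-\varphi_{X'}$. If $i\geq2$, then $X'\geq U_{i-1}^{10d}$ by \eqref{params}. We have
\[F_j-F_{i-1}=f+(F_j-\varphi_{U_j})+(\varphi_{X'}-F_{i-1}).\]
The second term contributes $\ll V_j^{\nu+2}U_j^{-2}\ll U_j^{-1}$ to \eqref{run}. The third is supported in $|m|\leq X$. By \eqref{params} and \eqref{means}, it contributes
\[\ll X^\nu\min\big(q^{-3/2},\,h^{1/10}/|s|\big)\ll h^{-1/2}.\]

We now compare $\Psi(f;s,q)$ with $\Phi(f;s,q)$. For $|m|\leq U_{i-1}$ we have $f(m)\ll(U_{i-1}/X')^2$, so these vectors contribute $\ll U_{i-1}^{-1}$ to each sum. The other vectors have levels $l\geq i$, and $|s|\leq T_l$. By \eqref{means}, replacing $E_m$ by $\bar E_m$ for them costs
\[\ll\sum_{l\geq i}U_l^\nu\sum_{n\geq1}n^{-3/2}\min(1,nT_l/Q_l)\ll T_i^{-1}.\]
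Lemma \ref{martingale} now gives $\Psi(f;s,q)=\Phi(f;s,q)+\mathcal O(U_{i-1}^{-1/3})$. Finally, either $f=0$ or Lemma \ref{high}(ii) applies to $\Phi(f;s,q)$. This proves \eqref{run}.
\end{proof}

\subsection{The High Frequencies: Proof of Lemma \ref{high}}

The key input is the following estimate, which we prove in Section \ref{secprob}.

\begin{lemma}\label{prob}
There is $\eta=\eta(d)\in(0,\frac1{10})$ with the following property. For each $\delta>0$ there are $c,T_*>0$, independent of the function $L$, such that
\[\mathbb P\Big(\sup_{T\leq|t|\leq2T}|G_i(f;t,\beta)|>\lambda T^{-c}\Big)\leq\lambda^{-4}T^{-c}\]
whenever $T\geq T_*$, $\lambda\geq1$, $\beta\in\R^d$, $0\leq i\leq d$, and $f=\chi(\cdot/M)$ is a fixed block with $\|\chi\|_{C^d}\leq1$ and $T^\delta\leq M\leq T^{\nu+3\eta}$.
\end{lemma}

We now fix $L$ growing so slowly that, for all large $T$, the choice $\delta=1/(2L(T)^2)$ gives $T\geq T_*$ and $T^{-c}\leq(\log T)^{-11}$.

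Put $\lambda_r=1$ in Case I, and $\lambda_r=r^{\nu/2}$ in Case II. In both cases $r^{-\nu-1}\lambda_r\leq r^{-3/2}$, and $|x|^{-\nu}\ll\lambda_r$ for all non-zero $x\in\Z^d\pm r\alpha$. Write $\LL_t=\log(|t|+2)$ and $Y_t=Y(|t|+2)$.

Apply Lemma \ref{prob} for dyadic $T$ and $M$, with $\beta=\pm r\alpha$ and $\lambda=\lambda_r(1+|y|)^d$, to the functions
\[\chi(\xi)=c_0(1+|y|)^{-d}(\psi_2-\psi_1)(\xi)\,e(y\cdot\xi/20)\qquad(y\in\Z^d),\]
where $c_0$ is a small constant. In Case I only $r=1$ is needed. The failure probabilities have a finite sum. Expanding a general block in a Fourier series, we deduce that almost surely
\begin{equation}\label{blocks}
G_i(f;t,\pm r\alpha)\ll\|f\|_*\lambda_r\LL_t^{-11}
\end{equation}
for all $t$, all $r$, and all blocks of size $Y_t\leq M\leq(|t|+2)^{\nu+2\eta}$. (For bounded $t$ this is trivial.) We fix a realisation satisfying \eqref{blocks}. The rest of this subsection is deterministic.

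\begin{lemma}\label{shell}
Let $\beta=\pm r\alpha$. For large $t$, $\Delta\asymp t^{\nu+\eta}$ and $4Y_t\leq V\leq\Delta$, we have
\begin{equation}\label{truncate}
\Pi_\Delta(t;\beta)=\tfrac1\pi\Re\big(\cc\,G(\psi_V;t,\beta)\big)+\mathcal O(\lambda_r\LL_t^{-10}).
\end{equation}
Moreover, for all real $t$ and all $M\geq(|t|+2)^{\nu+\eta}$,
\begin{equation}\label{shellsum}
\sum_{0\neq x\in\Z^d-r\alpha}|x|^{-\nu}\sum_\pm\big(1+M|t\mp\rho(\pm x)|\big)^{-N}\ll\lambda_r\LL_t^{-10}.
\end{equation}
\end{lemma}

\begin{proof}
Split $W_\Delta-\psi_V$ into blocks. Those of size above $t^{\nu+2\eta}$ are negligible, by the decay of $\hat\vartheta$. Those of size below $Y_t$ are negligible since $W_\Delta(\xi)-1\ll|\xi|/\Delta$. We apply \eqref{blocks} to the remaining $\mathcal O(\LL_t)$ blocks. In the same way, the terms of $\Pi_\Delta$ with $i\geq1$ are $\ll t^{-1}(Y_t^\nu+\lambda_r)$. This proves \eqref{truncate}.

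Let $\tau$ be large, and take $\Delta=\tau^{\nu+\eta}$ and $V=4Y_{2\tau}$. The sum $G(\psi_V;t,\beta)$ changes by $\mathcal O(V^{\nu+1}/\Delta)$ when $t$ changes by $\mathcal O(1/\Delta)$. Lemma \ref{sandwich} and \eqref{truncate} therefore give
\[\#\{x\in\Z^d-\beta:|\rho(x)-\tau|\leq\tau^{-\nu-\eta}\}\ll\lambda_r\tau^\nu\LL_\tau^{-10}.\]
For large $|t|$, covering by such shells bounds the terms of \eqref{shellsum} with $|t\mp\rho(\pm x)|\leq|t|/2$. In the other terms $|t\mp\rho(\pm x)|\gg|t|+|x|$, so they contribute $\ll\lambda_r/|t|$. For bounded $t$, \eqref{shellsum} is immediate.
\end{proof}

Next we remove the term $x=0$ from \eqref{poisson}. Define $G^\circ(f;t,r)$ to be $\cc\,G(f;t,0)-\cc\,I(f;t,0)$ in Case I, and $\cc\,G(f;t,r\alpha)$ in Case II. It obeys the trivial bound.

\begin{lemma}\label{allsizes}
Let $t\in\R$ and $r\geq1$.
\begin{enumerate}[label=(\roman*)]
\item For every block $f$ of size $M\geq Y_t$, we have $G^\circ(f;t,r)\ll\|f\|_*\lambda_r\LL_t^{-10}$.
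\item For $U\geq V\geq Y_t$, we have $G^\circ(\psi_U-\psi_V;t,r)\preceq\lambda_r\LL_t^{-10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_0=(|t|+2)^{\nu+\eta}$. For the $\mathcal O(\LL_t)$ dyadic sizes up to $M_0$, use \eqref{blocks}, together with Lemma \ref{wave}(i) for the subtracted integral.

For larger sizes use \eqref{poisson}. There are $\mathcal O(1)$ non-zero points $x$ with $|x|\leq1$. By Lemma \ref{wave}(i), the dyadic sizes $M\leq1/|x|$ contribute $\ll|x|^{-\nu}(1+|t|)^{-N}$ in total for each such $x$, which is acceptable. For the sizes above $1/|x|$, apply \eqref{shellsum} with Lemma \ref{wave}(ii) for part (i), and with Lemma \ref{wave}(iii) for part (ii). The terms involving $\Lambda\geq0$ are harmless. Indeed $\Re c_+=0$, while $\Re c_-=0$ for odd $d$ and $c_-=-1$ for $d=2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{high}]
Let $h=q+|s|+2$, $X=X(h)$ and $U\geq X$. M\"obius inversion and the homogeneity of $a$ and $H$ give
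\[\Phi(\varphi_U;s,q)=\sum_{r\geq1}(qr)^{-\nu-1}\sum_{k\mid r}\mu(k)\,G^\circ(\varphi_{U/k};qrs,qr)+Z_U.\]
In Case II, $Z_U=0$. In Case I we have $I(\varphi_{U/k};t,0)=k^{-\nu}I(\varphi_U;t/k,0)$, whence
\[Z_U=\frac1{\zeta(d)}\sum_{n\geq1}(qn)^{-\nu-1}\cc\,I(\varphi_U;qns,0).\]
By Lemma \ref{peak}, $\Re Z_U\leq0$ and $Z_X\ll q^{-3/2}\min(X^\nu,|s|^{-\nu})\ll h^{-1/4}$. We claim that
\begin{equation}\label{mobius}
\Phi(\varphi_U;s,q)=q^{-\nu-1}G^\circ(\psi_U;qs,q)+Z_U+\mathcal O((\log h)^{-2}).
\end{equation}

Since $\sum_{k\mid r}\mu(k)=0$ for $r>1$, the error in \eqref{mobius} is the above double sum with $\varphi_{U/k}$ replaced by $\varphi_{U/k}-\psi_U$. The block of size $M$ of this function has norm $\ll\min(1,(kM/U)^2)$, and vanishes for $M>2U$. These norms have sum $\ll\log(2k)$. Write $n=qr$ and $t=ns$. Lemma \ref{allsizes}(i) and the trivial bound give
\[G^\circ(\varphi_{U/k}-\psi_U;t,n)\ll\lambda_n\LL_t^{-10}\log(2k)+Y_t^\nu\min\big(1,(kY_t/X)^2\big).\]
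Here $Y_t\leq(nh)^{1/L(h)^2}\leq(nX)^{1/(100d)}$.

For $n\geq X^{1/4}$ we have $Y_t^\nu\leq n^{1/40}$. These terms contribute
\[\ll\sum_{n\geq X^{1/4}}n^{-3/2+1/30}\ll X^{-1/10}.\]
For $n<X^{1/4}$ we have $q<h^{1/2}$, so that $\LL_t\gg\log h$. The second term in the bound is then $\ll X^{-1}$. This proves \eqref{mobius}.

Part (i) follows from \eqref{truncate}, \eqref{mobius} with $q=1$ and $U=V=X$, and Lemma \ref{peak}. For part (ii), subtract \eqref{mobius} at $X$ from \eqref{mobius} at $U$. Since $X\geq Y(h^2)\geq Y_{qs}$, Lemma \ref{allsizes}(ii) gives
\[q^{-\nu-1}G^\circ(\psi_U-\psi_X;qs,q)\preceq q^{-3/2}\LL_{qs}^{-10}\ll(\log h)^{-2}.\]
Also $Z_U-Z_X\preceq h^{-1/4}$, which completes the proof.
\end{proof}

\subsection{Random Exponential Sums: Proof of Lemma \ref{prob}}\label{secprob}

We may assume $\delta\leq\frac14$. Put $k_0=\lceil2/\delta\rceil+3$, $M=T^\mu$ and $K=\lceil T^\epsilon\rceil$, where $\epsilon>0$ is small in terms of $d$ and $\delta$. In this subsection implied constants may depend on $\delta$ and $\epsilon$, but the exponents in $K^{\mathcal O(1)}$ and $T^{\mathcal O(\epsilon)}$ do not depend on $\epsilon$.

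\subsubsection{Initial reductions}

Define $j$ by $T_j\leq T<T_{j+1}$. For large $T$ we have $j\geq2k_0$ and $1/\varepsilon_j\leq K$, and step (B$_j$) has at most $K$ patches.

Vectors with $|m|>U_j$ have level above $j$. Their rounding terms therefore have total $C^{N_0}$-norm $\ll T^{-50d^2}$, and deleting them from $H$ changes $G_i$ by $\mathcal O(1/T)$. We do so. Then $H$ is the perturbation of step (B$_j$) plus a function independent of it.

For a cube $\tau$ in a patch $\PP$, let $S(\tau)=S(\tau;t)$ be the part of $G_i(f;t,\beta)$ with $m=q(\theta,1)$ and $\theta\in\tau$. Boundary directions are assigned to just one cube. Here $q\asymp M$. If $\tau$ has side $w\geq1/M$, the sum has $\ll M^dw^{d-1}$ terms, and so $S(\tau)\ll(Mw^2)^\nu$.

If $M\geq T$ and $w\geq T^{-1/2}K^{-3}$, we have instead
\begin{equation}\label{vdc}
S(\tau)\ll(Tw^2)^\nu(\log T)^d.
\end{equation}
This is van der Corput's second derivative test. Indeed, fix $q$, and split the range of $q\theta\in\Z^{d-1}$ into equal boxes of side $\asymp\ell=(M/T)^{1/2}$. The phase has definite Hessian of size $\ell^{-2}$, and its derivatives of order $2\leq n\leq d+1$ are $\ll\ell^{-n}$. By partial summation, a box contributes $\ll M^{-\nu-1}\prod_l\min(\ell,\|v_l\|^{-1})$, where $v$ is the gradient of the phase at its centre. These gradients are $\gg1/\ell$ apart, and lie in a cube of side $\mathcal O(Tw)$. Each $q$ therefore contributes $\ll M^{-\nu-1}(Tw\ell\log T)^{d-1}$, and \eqref{vdc} follows.

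Subdivide each patch repeatedly into $K^{d-1}$ equal \emph{children}, stopping once the side is at most $\min(M,T)^{-1/2}K^{-2}$. There are $\mathcal O(1)$ generations. By the two bounds above, cubes of the last generation satisfy $S(\tau)\ll K^{-2}(\log T)^d$.

Call some children of a cube of side $w$ \emph{separated} if their distances from each other and from $\theta_\PP$ are at least $C_0w/K$, where $C_0=C_0(d,k_0)$ is large. Call a cube \emph{bad} if, for some $t$, it has $k_0$ separated children with $|S|>\lambda K^{-d-1}$.

If $\tau$ is not bad, then for each $t$ all but $\mathcal O(1)$ of its children have $|S|\leq\lambda K^{-d-1}$. Hence
\[S(\tau)\ll\max_{\tau'\text{ a child}}|S(\tau')|+\lambda K^{-2}.\]
If no cube is bad, iterating this and summing over patches gives $|G_i|\leq\lambda K^{-1/2}$. It remains to bound the probability that some cube is bad.

\subsubsection{A multilinear estimate}

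Let $\tau$ be a subdivided cube with side $w=T^{-\omega}$ and centre $\theta_0$. Put $D=w+|\theta_0-\theta_\PP|=T^{-\sigma}$, so that
\[0\leq\sigma\leq\omega\leq\tfrac12\min(\mu,1)+3\epsilon.\]
Define
\begin{align*}
g_l&=\mu+(d-1)\omega-\big((2l-1)\omega+\sigma-1\big)_+-(d-1)\big((2l-2)\omega+\sigma-1\big)_+,\\
g_l^*&=(d-1)(2\omega-\mu)+\min\big(\mu+1-\sigma-(2l-2)\omega,\ \mu-\omega\big).
\end{align*}

\begin{lemma}\label{multi}
For $2\leq k\leq k_0$ and separated children $\tau_1,\dots,\tau_k$ of $\tau$,
\[\mathbb E\sup_{T\leq|t|\leq2T}\prod_{l\leq k}|S(\tau_l;t)|^2\ll K^{\mathcal O(1)}T^{1+\mu-g_1-\dots-g_k}.\]
The same holds with $g_k^*$ in place of $g_k$.
\end{lemma}

\begin{proof}
Let $F(t)=\prod_lS(\tau_l;t)$. Then $\sup|F|^2\ll M\int(|F|^2+|F'/M|^2)\,dt$. The function $F'/M$ is a sum of $k$ similar products, with an extra weight $2\pi iH(m)/M$ in one factor. So at the cost of a factor $TM$, we may fix $t$.

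Expand the square as a sum over $m_l=q_l(\theta_l,1)$ and $m_l'=q_l'(\theta_l',1)$, with $\theta_l,\theta_l'\in\tau_l$. The amplitude of each term is $\ll M^{-k(d+1)}$, as are its derivatives in the variables $\zeta_{\PP,\mathbf n}$. The phase is linear in these variables. Integrating by parts against their density, we see that the expectation of a term is smaller than any power of $1/T$ unless
\begin{equation}\label{system}
\Big|\sum_l\big(q_l(\theta_l-\theta_\PP)^{\mathbf n}-q_l'(\theta_l'-\theta_\PP)^{\mathbf n}\big)\Big|\leq K^2/T\qquad(1\leq|\mathbf n|\leq2k_0).
\end{equation}
We must count the solutions of \eqref{system}.

As $C_0$ is large, there is a unit vector $v$ such that projection onto $v$ preserves the distances between $\tau_1,\dots,\tau_k$ and $\theta_\PP$, up to a constant factor. Put
\[u=(\theta-\theta_0)/w,\qquad z=v\cdot u,\qquad y=q\,v\cdot(\theta-\theta_\PP)/D.\]
Then $M/K\ll|y|\ll M$ for all our vectors, and values of $z$ from different children differ by $\gg1/K$. Let $p(u)$ be a polynomial of degree $n<2k_0$ with bounded coefficients. Then $yp(u)/q$ is a polynomial in $\theta-\theta_\PP$ without constant term, so \eqref{system} implies
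\begin{equation}\label{moments}
\sum_l\big(y_lp(u_l)-y_l'p(u_l')\big)\ll K^2\EE_n,\qquad\text{where }\EE_n=(TDw^n)^{-1}.
\end{equation}

There are $\ll(M^dw^{d-1})^k$ choices of $m_1,\dots,m_k$. We fix these, and choose $m_k',m_{k-1}',\dots,m_1'$ in turn. Suppose that two solutions $(m')$ and $(m'')$ agree in the indices above $l$. Subtract the corresponding relations \eqref{moments}, and take
\[p=\prod_{i<l}(z-z_i')(z-z_i'').\]
This annihilates the indices below $l$, and is $\gg K^{-2k}$ in modulus on $\tau_l$. Using $p$ times a coordinate of $u-u_l''$ gives $|u_l'-u_l''|\ll K^{\mathcal O(1)}\EE_{2l-1}/M$. Using $p$ itself then gives $|q_l'-q_l''|\ll K^{\mathcal O(1)}\EE_{2l-1}$. So the number of choices for $m_l'$ is
\[\ll K^{\mathcal O(1)}(1+\EE_{2l-1})(1+w\EE_{2l-1})^{d-1}.\]
Multiplied by $M^dw^{d-1}\cdot M^{-d-1}$, this is $\ll K^{\mathcal O(1)}T^{-g_l}$. The first assertion follows.

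For the second, we count $m_k'$ differently. Let $\mathbf z=(1,z,\dots,z^{k-1})^{\mathsf T}$ and $\mathcal H=\sum_ly_l\mathbf z_l\mathbf z_l^{\mathsf T}$. The entries of $\mathcal H$ are $\ll M$, and Vandermonde's formula gives $|\det\mathcal H|\gg K^{-\mathcal O(1)}M^k$. By \eqref{moments}, the matrix $\mathcal H-y_k'\mathbf z_k'\mathbf z_k'^{\mathsf T}$ is within $\mathcal O(K^2\EE_{2k-2})$ of a matrix of rank less than $k$. Its determinant is thus $\ll K^2\EE_{2k-2}M^{k-1}$. This determinant equals $(1-\Theta(m_k'))\det\mathcal H$, where $\Theta=y\,\mathbf z^{\mathsf T}\mathcal H^{-1}\mathbf z$. Therefore
\[\Theta(m_k')-1\ll K^{\mathcal O(1)}\EE_{2k-2}/M.\]

As a function on $\R^d$, $\Theta$ is homogeneous of degree $1$. Near our vectors its gradient is $\ll K^{\mathcal O(1)}/(Mw)$. Hence the unit cubes centred at the admissible $m_k'$ lie in a region where
\[|\Theta-1|\ll\delta'=K^{\mathcal O(1)}\Big(\frac{\EE_{2k-2}}M+\frac1{Mw}\Big).\]
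This region lies in a sector of radius $\mathcal O(M)$ and aperture $\mathcal O(w)$. By homogeneity it meets each ray in length $\ll\delta'M$. So there are $\ll\delta'M^dw^{d-1}$ choices for $m_k'$, which gives the exponent $g_k^*$.
\end{proof}

\subsubsection{Completion of the proof}

The number of cubes with given $w$, and with $D$ in a given dyadic range, is $\ll K(D/w)^{d-1}$. Each has $K^{\mathcal O(1)}$ tuples of children. Also $g_1=\mu+(d-1)\omega+\mathcal O(\epsilon)$. By Lemma \ref{multi} and Markov's inequality, the probability that one of these cubes is bad is
\[\ll\lambda^{-4}T^{1-\Gamma+\mathcal O(\epsilon)}.\]
Here $\Gamma$ is the maximum, over $2\leq k\leq k_0$, of
\[\Gamma_k=(d-1)\sigma+g_2+\dots+g_k\qquad\text{and}\qquad\Gamma_k^*=\Gamma_k-g_k+g_k^*.\]
We claim that $\Gamma>1$ on the compact set
\[\delta\leq\mu\leq\nu,\qquad0\leq\sigma\leq\omega\leq\tfrac12\min(\mu,1).\]

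If $(2k_0-1)\omega+\sigma\leq1$, then $\Gamma_{k_0}\geq(k_0-1)\delta>1$. Otherwise put $x=(1-\sigma)/\omega$, so that $1\leq x<2k_0-1$. Choose $2\leq k\leq k_0$ with $2k-3\leq x\leq2k-1$. Since $\mu\geq2\omega$, we have $g_l\geq(d+1)\omega$ for $l<k$, and
\[g_k\geq\omega\big(d+1-(2k-1-x)-(d-1)(2k-2-x)_+\big).\]
Summing, and using $1=\sigma+x\omega$, we obtain
\begin{equation}\label{gamma}
\Gamma_k-1\geq(d-2)\sigma-\omega+(d-1)\omega\min(k-1,\,x-k+1).
\end{equation}
The minimum is at least $(x-1)/2$, so
\[\Gamma_k-1\geq\nu-(\nu+1)\omega+(\nu-1)\sigma.\]
\begin{itemize}
\item If $d\geq4$, this is positive, since $\omega\leq\frac12$.
\item If $d=3$, it is positive unless $\omega=\frac12$. In that case we may take $k=2$, and \eqref{gamma} gives $\Gamma_2-1\geq\frac12-\sigma$. The only point left is $(\mu,\omega,\sigma)=(1,\frac12,\frac12)$, where $\Gamma_2^*=\frac32$.
\item If $d=2$, it equals $(1-3\omega-\sigma)/2$, and $\sigma\leq\omega\leq\frac14$. The only point left is $(\mu,\omega,\sigma)=(\frac12,\frac14,\frac14)$, where $\Gamma_3^*=\frac54$.
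\end{itemize}
This proves the claim.

The function $\Gamma$ is continuous, and can only increase with $k_0$. Applying the claim with $\delta=\frac14$, we find $\eta=\eta(d)>0$ such that $\Gamma>1$ persists for $\mu\leq\nu+3\eta$. For given $\delta$, compactness then provides $c'>0$ such that $\Gamma\geq1+c'$ throughout our range of parameters, for all small $\epsilon$. Take $\epsilon$ small in terms of $c'$, and sum over $w$ and $D$. The probability that some cube is bad is at most $\lambda^{-4}T^{-c'/2}$. This proves Lemma \ref{prob}, with $c=\min(\epsilon/3,c'/2)$. \qed

\end{document}
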